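\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}{Claim}[thm]
\numberwithin{equation}{section}

\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\Vol{\mathrm{Vol}}
\def\dvol{d\mathrm{vol}}
\def\tr{\operatorname{tr}}
\def\e{\varepsilon}
\def\a{\alpha}
\def\b{\beta}
\def\R{\mathbb{R}}
\def\df{\mathfrak{e}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cW{\mathcal{W}}

\begin{document}

\title[Uniqueness of Ricci flows under a lower curvature bound]
{Uniqueness of Ricci flows from metric initial data under a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a complete Ricci flow with $|\Rm|\leq \a/t$ is determined by its initial distance function, provided that its second intermediate Ricci curvature is bounded from below. This covers lower bounds on the Ricci curvature in dimension three, and on the sectional or PIC1 curvature in every dimension. The initial space is not assumed to be compact, non-collapsed or anywhere regular. In particular, every uniformly non-collapsed three-dimensional Ricci limit space carries a canonical Ricci flow.
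\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A smooth family of Riemannian metrics $g(t)$ on a connected manifold $M^n$ is a Ricci flow, in the sense of Hamilton \cite{Ham82}, if
\[
\partial_t g(t)=-2\Ric(g(t)).
\]
We consider flows which are defined for $t\in(0,T]$, and whose initial data is the metric space obtained as the limit of $(M,d_{g(t)})$ as $t\to0^+$.

Such flows exist for a large class of singular spaces. Simon--Topping \cite{ST21,ST22}, following work of Hochard \cite{Hoc16}, constructed one out of every uniformly non-collapsed three-dimensional Ricci limit space. Bamler--Cabezas-Rivas--Wilking \cite{BCW19} and Lai \cite{Lai19} developed the theory in higher dimensions, where the lower bound is imposed on the PIC1 curvature. In each case the flow is a subsequential limit of smooth flows. This leaves open whether it depends only on the limit space.

We show that it does. For $n\geq3$ we write $\Ric_2(g)\geq-\kappa$ if
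\[
\mathrm{sec}(e_1,e_3)+\mathrm{sec}(e_2,e_3)\geq-\kappa\quad\text{for all orthonormal } e_1,e_2,e_3 .
\]

\begin{thm}\label{thm:main}
Let $n\geq 3$, and let $(M^n,g(t))$ and $(\tilde M^n,\tilde g(t))$, $t\in(0,T]$, be complete Ricci flows. Assume that there are $\kappa,\a>0$ for which both flows satisfy
\begin{enumerate}
\item[(i)] $\Ric_2\geq-\kappa$;
\item[(ii)] $|\Rm|\leq\a t^{-1}$.
\end{enumerate}
Put $d_0:=\lim_{t\to0^+}d_{g(t)}$ and $\tilde d_0:=\lim_{t\to0^+}d_{\tilde g(t)}$. Then every isometry $\Phi:(M,d_0)\to(\tilde M,\tilde d_0)$ is a diffeomorphism, and $\Phi^*\tilde g(t)=g(t)$ on $M\times(0,T]$.
\end{thm}

\begin{rem}
(a) For $n=3$, condition (i) says exactly that $\Ric\geq-\kappa$. In all dimensions it follows from a lower bound on the sectional curvature. It also follows from a lower PIC1 bound, that is from $\Rm+\frac\kappa2\mathrm{Id}\in\mathrm{C}_{\mathrm{PIC1}}$. Here $\mathrm{Id}$ is the curvature operator of the unit sphere, and $\mathrm{C}_{\mathrm{PIC1}}$ is the cone of weakly PIC1 curvature operators, which for $n=3$ is $\{\Ric\geq0\}$.\\
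(b) Taking the product with $\R$ gives the same result for surfaces with Gauss curvature bounded from below.\\
(c) Flower--Lee--Schulze \cite[Theorem 1.1]{FLS26} proved the conclusion with $\mathrm{sec}\geq0$ in place of (i). In \cite[Theorem 1.2]{FLS26} they allow a negative lower bound on the complex sectional curvature, for compact initial data which is smooth off a closed null set and weakly PIC2 near that set. Flower \cite{Flo26} treated uniformly non-collapsed flows with $\mathrm{sec}\geq-1$ coming out of uniformly Reifenberg spaces. These three results assume (ii), and they are special cases of Theorem \ref{thm:main}.\\
(d) Uniqueness fails without curvature assumptions. Topping--Yin \cite{TY21} found a non-static flow which attains the Euclidean plane in the distance sense, and Deruelle--Ozuch--Schulze \cite{DOS26} showed that an unstable expander produces many flows out of the same cone. For $n\geq4$ we do not know whether (i) can be weakened to $\Ric\geq-\kappa$.
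\end{rem}

For non-collapsed flows with a lower PIC1 bound, no upper curvature bound has to be assumed.

\begin{thm}\label{thm:pic1}
Let $n\geq3$, and let $(M^n,g(t))$ and $(\tilde M^n,\tilde g(t))$, $t\in(0,T]$, be complete Ricci flows with $\Rm+\kappa\,\mathrm{Id}\in\mathrm{C}_{\mathrm{PIC1}}$.
\begin{enumerate}
\item[(a)] If both manifolds are closed and their diameters stay bounded as $t\to0^+$, then $d_0$ and $\tilde d_0$ exist and the conclusion of Theorem \ref{thm:main} holds.
\item[(b)] If for each flow all unit balls have volume at least $v_0>0$ along some sequence of times tending to $0$, then the same is true with $T$ replaced by $\min\{T,\hat T(n,\kappa,v_0)\}$.
\end{enumerate}
\end{thm}

Now let $X$ be a pointed Gromov--Hausdorff limit of complete $n$-manifolds which satisfy $\Rm+\kappa\,\mathrm{Id}\in\mathrm{C}_{\mathrm{PIC1}}$ and whose unit balls all have volume at least $v_0$. By \cite[Theorem 1.8]{ST21} and the proof of \cite[Corollary 1.3]{Lai19}, there is a complete Ricci flow satisfying (i) and (ii), for some constants, with $(M,d_0)$ isometric to $X$. This equips $X$ with a smooth structure and a Ricci flow. Theorem \ref{thm:main} immediately gives the following.

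\begin{cor}
This smooth structure, and this Ricci flow up to its time of existence, depend only on the metric space $X$. Every isometry of $X$ is smooth and preserves the flow.
\end{cor}

For smooth initial metrics, uniqueness is due to Hamilton \cite{Ham82} and DeTurck \cite{DeT83} on closed manifolds, to Chen--Zhu \cite{CZ06} and Kotschwar \cite{Kot14} for complete flows of bounded curvature, and to Lee \cite{Lee25} under (ii). Besides the results in the remark above, uniqueness from rough data is known for Radon measures on surfaces \cite{TY24} and under two-sided curvature bounds \cite{CMZ25}. The closest result under a lower PIC1 bound is the stability theorem of Chan--Lavoyer--Lee \cite{CLavL26}, which extends that of Chan--Lai--Lee \cite{CLaiL25}. It gives uniqueness among Ricci--DeTurck flows which are already known to be $L^\infty$-close to a given non-collapsed flow. In our setting no such closeness is given, and most of the work goes into producing it.

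\medskip

\noindent{\bf Outline of proof.} We take two ideas from \cite{FLS26}. One is to smooth $\Phi$ by a heat flow. The other is to compare the volumes of the two flows by means of contracting maps in both directions. In \cite{FLS26} these maps are $1$-Lipschitz solutions of the harmonic map heat flow, as in Bamler--Brendle \cite{BB15}, and this relies on the sign of the sectional curvature. We use area decreasing maps instead, and move their graphs by mean curvature. This flow goes back to Wang \cite{Wan02} and Tsui--Wang \cite{TW04}. It was coupled to the Ricci flow, and related to PIC1, by Lee--Tam--Wan \cite{LTW23}.

The negative lower bound in (i) is absorbed by letting the domain expand slightly. The resulting maps come with no useful Lipschitz bound, and we have no convex weight like the Busemann function in \cite{FLS26}. The main new step replaces both. We find a closed system of local integral inequalities for three quantities: the volume lost by the map, the excess area of its graph, and the difference between solutions of the two heat equations with the same initial data. It shows that at time $t$ the maps are isometric up to an $L^1$ error of relative size $O(t)$. White's regularity theorem \cite{Whi05} turns this into smooth closeness at a polynomial rate. A stability estimate, which does not need non-collapsing, then finishes the proof.

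In \S\ref{sec:dist} we discuss distances and the heat equation, and in \S\ref{sec:mcf} the mean curvature flow of graphs. The area decreasing maps are constructed in \S\ref{sec:maps}. The integral estimate is proved in \S\ref{sec:int} and made pointwise in \S\ref{sec:pt}. We prove the stability estimates in \S\ref{sec:stab} and the two theorems in \S\ref{sec:proof}.

\section{Distances and the heat equation along Ricci flow}\label{sec:dist}

Until \S\ref{sec:proof} we work under the assumptions of Theorem \ref{thm:main}. After a parabolic rescaling we have $\Ric_2\geq-2$, and hence $\Ric\geq-(n-1)$. Unless stated otherwise, $C$ denotes a constant depending only on $n$ and $\a$. Complete flows of bounded curvature are unique \cite{CZ06}, so we may assume that $T\leq 1$ is small in terms of $n$ and $\a$. By Shi's estimates \cite{Shi89}, $|\nabla^m\Rm|\leq C_mt^{-1-m/2}$. Everything said about $g$ also applies to $\tilde g$. We write $d_t=d_{g(t)}$.

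\begin{lma}[{\cite[Lemma 3.1]{ST21}}]\label{lma:dist}
The limit $d_0$ exists and is a distance which induces the topology of $M$. There is $\b=\b(n,\a)$ such that
\[
d_s-\b(\sqrt t-\sqrt s)\leq d_t\leq e^{(n-1)(t-s)}d_s\qquad\text{for } 0\leq s\leq t\leq T.
\]
For $s>0$, the first inequality only requires completeness and $|\Rm|\leq\a t^{-1}$.
\end{lma}

In particular $(M,d_0)$ is a proper length space. We denote its balls by $B_0$, and those of $(\tilde M,\tilde d_0)$ by $\tilde B_0$. Let $r\leq1$. By volume comparison, $\Vol_{g(t)}B_0(p,r)\leq Cr^n$, and $B_0(p,10r)$ is covered by $C$ balls $B_0(q,r)$. Moreover $\Vol_{g(t)}B_0(p,1)\geq C^{-1}\Vol_{g(T)}B_0(p,1)$. Thus volume comparison and \cite[Theorem 4.7]{CGT82} give, for each compact $\Omega\subset M$, a constant $c_\Omega>0$ with
\begin{equation}\label{eq:inj}
\mathrm{inj}_{g(t)}\geq c_\Omega\sqrt t\quad\text{on }\Omega\times(0,T].
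\end{equation}

\begin{lma}\label{lma:cover}
It suffices to prove Theorem \ref{thm:main} for simply connected manifolds.
\end{lma}
\begin{proof}
The lift of $g(t)$ to the universal cover satisfies the same assumptions. By Lemma \ref{lma:dist}, its initial distance is a length metric which induces the manifold topology, and $d_0$ is the quotient of this distance by the deck group. So the covering map is a local isometry of the initial distances. The homeomorphism $\Phi$ therefore lifts to a homeomorphism of length spaces which is a local isometry, and hence an isometry. The conclusion for the lift implies the conclusion for $\Phi$.
\end{proof}

From now on, $M$ and $\tilde M$ are oriented so that $\Phi$ preserves the orientation. We write $\Box=\partial_t-\Delta_{g(t)}$.

\begin{lma}\label{lma:heat}
Let $u_0:(M,d_0)\to\R^Q$ be bounded and $L$-Lipschitz. Then there is a solution of $\Box u=0$ on $M\times(0,T]$ with
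\[
|u-u_0|\leq CL\sqrt t,\qquad \|du\|_{op}\leq L,\qquad|\nabla^mu|\leq C_mLt^{(1-m)/2}\quad(m\geq2).
\]
The constants may depend on $Q$. We call $u$ the heat extension of $u_0$.
\end{lma}
\begin{proof}
Let $Q=1$. The function $\inf_y\{u_0(y)+Ld_s(\cdot,y)\}$ is $L$-Lipschitz for $g(s)$, and by Lemma \ref{lma:dist} it lies between $u_0-L\b\sqrt s$ and $u_0$. Let $u_s$ be the bounded solution of the heat equation on $M\times[s,T]$ with this initial value. The curvature is bounded on $[s,T]$ and $\Box|\nabla u_s|^2\leq0$, so $|\nabla u_s|\leq L$. Interior estimates for $du_s$ give $|\nabla^mu_s|\leq C_mL(t-s)^{(1-m)/2}$. Integrating the case $m=2$ in time gives $|u_s-u_0|\leq CL\sqrt t$. We let $s\to0$ along a sequence.

By the maximum principle, there is at most one bounded solution which attains $u_0$ uniformly. So $u$ depends linearly on $u_0$. For $Q>1$ we extend each component, and apply the scalar estimates to $\langle u,z\rangle$ for unit vectors $z\in\R^Q$.
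\end{proof}

For $p\in M$ we let $u_p\geq0$ and $\tilde u_p\geq 0$ be the heat extensions of
\[
\min\{d_0(p,\cdot),1\}\qquad\text{and}\qquad\min\{\tilde d_0(\Phi(p),\cdot),1\}.
\]

\section{Evolution equations of graphical mean curvature flow}\label{sec:mcf}

In this section $g(t)$ and $\tilde g(t)$ are at first arbitrary smooth families of metrics on $n$-manifolds $N$ and $\tilde N$. We give $N\times\tilde N$ the metric
\[
G=\tfrac12(g\oplus\tilde g).
\]
Let $\Gamma$ be the graph of a map $F:N\to\tilde N$, with induced metric $\eta$ and area element $dA$. We identify $\Gamma$ with $N$ when convenient. Put $S=\frac12(g-F^*\tilde g)$, so that $g=\eta+S$ and $F^*\tilde g=\eta-S$. Note that $S$ is the restriction to $\Gamma$ of a parallel tensor.

At a given point, choose orthonormal frames $e_a$ for $g$ and $\tilde e_a$ for $\tilde g$ with $dF(e_a)=\lambda_a\tilde e_a$ and $\lambda_1\geq\dots\geq\lambda_n\geq0$. Components of tensors on $N$ and $\tilde N$, and the sectional curvatures $K_{ab}$ and $\tilde K_{ab}$, refer to these frames. The eigenvalues and unit eigenvectors of $S$ with respect to $\eta$ are
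\[
S_a=\frac{1-\lambda_a^2}{1+\lambda_a^2}\in(-1,1],\qquad E_a=\big(\sqrt{1+S_a}\,e_a,\ \sqrt{1-S_a}\,\tilde e_a\big).
\]
We set $|S|=\max_a|S_a|$ and $\Theta=S_1+S_2$. Then $\Theta\geq0$ if and only if $\lambda_1\lambda_2\leq1$, that is, if and only if $F$ does not increase two-dimensional area.

Where orientations are given, we define $J$ and $\tilde J$ by $\dvol_g=J\,dA$ and $F^*\dvol_{\tilde g}=\tilde J\,dA$. Thus
\[
J=\prod_a\sqrt{1+S_a},\qquad\tilde J=\pm\prod_a\sqrt{1-S_a}.
\]
We put $\mu=J-\tilde J$ and $\df=|S|+\mu$.

\begin{lma}\label{lma:alg}
Let $n\geq3$ and $\Theta\geq0$. Then
\begin{enumerate}
\item[(a)] $|\tilde J|\leq J\leq 2^{n/2}$, $\ \mu\geq\frac12J|S|$, and $|1-J|+|1-\tilde J|\leq C\df$;
\item[(b)] $J-(1+S_a)\leq C\mu$ and $\tilde J-(1-S_a)\leq C\mu$ for all $a$;
\item[(c)] $\df\leq2-J-\tilde J+C\mu$.
\end{enumerate}
\end{lma}
\begin{proof}
We have $|S|=S_n$, $\lambda_1\lambda_2\leq1$, and $\lambda_a\leq1$ for $a\geq2$. Since $n\geq3$,
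\[
|\tilde J|/J=\lambda_1\cdots\lambda_n\leq\lambda_n\leq\sqrt{1-S_n}\leq1-\tfrac12|S|.
\]
Clearly $|1-J|+\big|1-|\tilde J|\big|\leq C|S|$. This gives (a).

Both left hand sides in (b) are at most $\min\{J,C|S|\}$. If $|S|\geq\frac12$ then $J\leq4\mu$. If $|S|\leq\frac12$ then $J\geq2^{-n/2}$, and so $|S|\leq C\mu$. This gives (b).

If $J\leq\frac12$ then $2-J-\tilde J\geq1\geq|S|$. If $J\geq\frac12$ then $|S|\leq4\mu$ and $2-J-\tilde J\geq2-2J\geq-C|S|$. This gives (c).
\end{proof}

Now let the graphs $\Gamma(t)$ move by their mean curvature vector $H$ with respect to $G(t)$. Put $\Box_\Gamma=\frac d{dt}-\Delta_\eta$, where $\frac d{dt}$ follows the normal motion. For a function $\psi$ on the product we have $\Box_\Gamma\psi=\partial_t\psi-\tr_\Gamma\nabla^2\psi$. So for functions $u$ on $N$ and $\tilde u$ on $\tilde N$,
\begin{equation}\label{eq:box}
\Box_\Gamma u=\Box u-\sum_aS_a\nabla^2_{aa}u,\qquad
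\Box_\Gamma\tilde u=\tilde\Box\tilde u+\sum_aS_a\tilde\nabla^2_{aa}\tilde u .
\end{equation}
This is the reason for the factor $\frac12$ in $G$. Writing $\dot g=\partial_tg$, we also have
\begin{equation}\label{eq:area}
\frac d{dt}dA=(\omega-|H|^2)\,dA,\qquad
\omega=\frac14\sum_a\big[(1+S_a)\dot g_{aa}+(1-S_a)\dot{\tilde g}_{aa}\big].
\end{equation}

Let $\kappa_g(x,t)\geq0$ be the least number with $\Ric_2(g)\geq-\kappa_g$ at $(x,t)$, and put
\[
\cA(g)=\lambda_{\min}\big(\tfrac12\dot g+\Ric(g)\big)-n\kappa_g .
\]

\begin{lma}\label{lma:exist}
Let $N^n$ be closed, with metrics $g(t)$, $t\in[0,T/2)$, satisfying $\cA(g)\geq n$. Let the target be the Ricci flow $(\tilde M,\tilde g(\sigma+t))$ of Theorem \ref{thm:main}, where $0<\sigma<T/2$. Let $f:N\to\tilde M$ be smooth with $f^*\tilde g(\sigma)<g(0)$. Then the mean curvature flow of the graph of $f$ exists on $[0,T/2)$ and consists of graphs with $\Theta>0$.
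\end{lma}
\begin{proof}
We use the following criterion, which is \cite[Theorem 2.1]{LTW23} and is based on \cite{Wan02}. For closed manifolds with smoothly evolving metrics, a graphical mean curvature flow on $[0,t_0)$ with $\inf\Theta>0$ extends as a graphical flow beyond $t_0$.

Let $\tilde\rho$ be the heat extension of $\min\{\tilde d_0(\tilde x_0,\cdot),R\}$, with $R$ large. By \eqref{eq:box}, $\Box_\Gamma\tilde\rho\leq Ct^{-1/2}$. So the images of the maps stay in a fixed compact subset of $\tilde M$. We may change $\tilde M$ far outside this set to make it closed. It remains to bound $\Theta$ from below on $[0,t_0)$ for $t_0<T/2$.

Extend the $E_a$ to a local orthonormal frame, by radial parallel transport in space and by Uhlenbeck's trick in time, and let $S_{aa}=S(E_a,E_a)$. Let $A^b_{al}$ be the component of the second fundamental form along the unit normal $(-\sqrt{1-S_b}\,e_b,\sqrt{1+S_b}\,\tilde e_b)$. At the given point we have $\nabla_lS_{aa}=-2\sqrt{1-S_a^2}\,A^a_{al}$. By \cite[Lemma 3.1]{LTW23}, applied to $\frac12g$ and $\frac12\tilde g$,
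\[
\Box_\Gamma S_{aa}=2\sum_{b,l}(S_a+S_b)(A^b_{al})^2+(1-S_a^2)\gamma_a,
\]
where
\begin{align*}
\gamma_a&=\tfrac12(\dot g_{aa}-\dot{\tilde g}_{aa})+\sum_{b\neq a}\big[(1+S_b)K_{ab}-(1-S_b)\tilde K_{ab}\big]\\
&=\big(\tfrac12\dot g+\Ric(g)\big)_{aa}+\sum_{b\neq a}(K_{ab}+\tilde K_{ab})S_b .
\end{align*}

Consider a spatial minimum of $\Theta$ at which $\Theta>0$. There $S_a+S_b>0$ for $a\neq b$. So the terms of $\Box_\Gamma(S_{11}+S_{22})$ which involve $A$ are at least
\[
4\sum_l\big[S_1(A^1_{1l})^2+S_2(A^2_{2l})^2\big].
\]
This is non-negative if $S_1\geq0$. If $S_1<0$, then $\nabla(S_{11}+S_{22})=0$ and $S_2>|S_1|$ give $|A^1_{1l}|\leq|A^2_{2l}|$, and again it is non-negative.

Let $C'$ denote constants which depend on the two families of metrics on $[0,t_0]$. Since $0\leq S_b\leq1$ for $b\geq3$,
\[
\gamma_1+\gamma_2\geq2n(1+\kappa_g)+(K_{12}+\tilde K_{12})\Theta-(n-2)(\kappa_g+2)\geq-C'\Theta .
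\]
Hence
\[
\Box_\Gamma(S_{11}+S_{22})\geq(1-S_2^2)(\gamma_1+\gamma_2)+(S_2-S_1)\Theta\gamma_1\geq-C'\Theta.
\]
The maximum principle gives $\min\Theta(t)\geq e^{-C't}\min\Theta(0)>0$.
\end{proof}

We also need White's local regularity theorem \cite{Whi05} in a moving background. We include the argument in the form in which it will be used. For $z_0\in\R^{2n}$ and $\tau>0$, let $\rho_{z_0,\tau}(z)=(4\pi\tau)^{-n/2}e^{-|z-z_0|^2/4\tau}$.

\begin{lma}\label{lma:white}
Let $G_k(t)$ be metrics on balls exhausting $\R^{2n}$, which converge to the Euclidean metric in $C^\infty_{loc}(\R^{2n}\times[0,1])$. Let $\Gamma_k(t)$, $t\in[0,1]$, be properly embedded $n$-dimensional mean curvature flows with respect to $G_k(t)$. Suppose that the area measures of $\Gamma_k(0)$ converge to a Radon measure $\mathfrak m$ with $\int\rho_{z_0,\tau}\,d\mathfrak m\leq1$ for all $z_0$ and $\tau$. Then the second fundamental forms, and each of their derivatives, are bounded independently of large $k$ on compact subsets of $\R^{2n}\times(0,1]$.
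\end{lma}
\begin{proof}
Let $(z_0,t_0)$ range in a compact subset of $\R^{2n}\times(0,1]$. Fix $R\geq n$ and let $k$ be large. The assumption gives $\mathfrak m(B_{4R}(z_0))\leq CR^n$. The function $(9R^2-|z-z_0|^2-3nt)_+^3$ is a subsolution of $\Box_\Gamma$. So $\Gamma_k(t)\cap B_{2R}(z_0)$ has area at most $CR^n$ for all $t$.

For compactly supported $\psi\geq0$, Huisken's computation \cite{Hui90} gives $\frac d{dt}\int\psi\,dA\leq\int\mathcal Q(\psi)\,dA$, where
\[
\mathcal Q(\psi)=\partial_t\psi+\tr_\Gamma\nabla^2\psi+\psi^{-1}|\nabla^\perp\psi|^2+\tfrac12\psi\,\tr_\Gamma\dot G_k .
\]
Let $\tau=t_0-t$, and define $\rho=\rho_{z_0,\tau}$ using the constant metric $G_k(z_0,t_0)$. For that metric $\mathcal Q(\rho)=0$. It follows that there are $\e_k\to0$ such that on $B_{2R}(z_0)$,
\[
\mathcal Q(\rho)\leq\e_k\tau^{-1/2}\big(1+|z-z_0|^2/\tau\big)^{3/2}\rho\leq C\e_k(\tau^{-3/4}\rho+1).
\]
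For the last step, distinguish whether or not $|z-z_0|^2/\tau\leq\tau^{-1/6}$; compare \cite{Ham93}. Let $\chi$ be a cutoff function between $B_R(z_0)$ and $B_{2R}(z_0)$ with $|\nabla\chi|^2\leq C\chi$. Then $\mathcal Q(\chi\rho)\leq\chi\mathcal Q(\rho)+Ce^{-R^2/8}$. Integrating in time, we obtain
\[
\int_{\Gamma_k(t)}\chi\rho\,dA\leq1+CR^ne^{-R^2/8}+o(1)\qquad\text{as }k\to\infty,
\]
uniformly in $(z_0,t_0)$ and $0\leq t<t_0$.

If the second fundamental forms were not locally bounded, point picking would produce a smooth ancient mean curvature flow in $\R^{2n}$ whose second fundamental form has norm one at $(0,0)$. Since $R$ is arbitrary, its Gaussian density ratios about $(0,0)$ would be at most one. By the equality case of the monotonicity formula it would be a plane, which is a contradiction. The derivative bounds follow from standard interior estimates.
\end{proof}

\section{Area decreasing maps between the two flows}\label{sec:maps}

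\subsection{Smoothing the initial isometry}
The next lemma is a variant of the smoothing in \cite[\S4]{FLS26}.

\begin{lma}\label{lma:smooth}
Let $D\subset M$ be compact and $0<\sigma<T$. For all sufficiently small $s>0$ there is a smooth map $f$ from a neighbourhood of $D$ to $\tilde M$ such that
\[
f^*\tilde g(\sigma)<e^{2n\sigma}g(s)\quad\text{and}\quad\tilde d_0(f,\Phi)\leq\sigma\qquad\text{on }D.
\]
\end{lma}
\begin{proof}
Let $\iota:(\tilde M,\tilde g(\sigma))\to\R^Q$ be an isometric embedding \cite{Nas56}, and let $\tilde U\Subset\tilde M$ be an open neighbourhood of $\Phi(D)$. Let $u_0$ be $\iota\circ\Phi$, followed by the nearest point projection onto a closed ball containing $\iota(\tilde U)$. Then $u_0$ is bounded and $e^{(n-1)\sigma}$-Lipschitz for $d_0$. Let $u$ be its heat extension. On a small neighbourhood of $\iota(\Phi(D))$, the nearest point projection $\pi$ onto $\iota(\tilde U)$ is smooth with $\|d\pi\|_{op}<e^\sigma$. By Lemma \ref{lma:heat}, the map $f=\iota^{-1}\circ\pi\circ u(\cdot,s)$ has the required properties for small $s$.
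\end{proof}

\subsection{Expanding and closing up the domain}
For $0<s\leq\sigma<T/2$ and $0\leq t\leq T/2$, define
\begin{gather*}
\Lambda(t)=e^{2n\sigma+8nt},\qquad\tau(t)=s+\int_0^t\Lambda^{-1},\\
g^\sharp(t)=\Lambda(t)\,g(\tau(t)),\qquad\tilde g^\sharp(t)=\tilde g(\sigma+t).
\end{gather*}
As $T$ is small, $1\leq\Lambda\leq2$ and $t/2\leq\tau\leq T$. We have $\frac12\dot g^\sharp+\Ric(g^\sharp)=4ng^\sharp$, and therefore $\cA(g^\sharp)\geq2n$.

To apply Lemma \ref{lma:exist} we need a closed domain. We obtain one by a conformal change, in the spirit of \cite{Hoc16}. It is important that the set $D$ below does not depend on $s$, because $s$ depends on $D$ in Lemma \ref{lma:smooth}. Fix $x_0\in M$.

\begin{lma}\label{lma:close}
For each $R>0$ there is a compact set $D\subset M$ with the following property. For all $s,\sigma$ as above, there are a closed manifold $N$ containing $B_0(x_0,R)$ as an open subset, a smooth map $P:N\to D$, and metrics $\hat g(t)$ on $N$ such that
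\begin{enumerate}
\item[(a)] $P=\mathrm{id}$ and $\hat g=g^\sharp$ on $B_0(x_0,R)$;
\item[(b)] $\hat g\geq P^*g^\sharp$ and $\cA(\hat g)\geq n$ on $N\times[0,T/2]$.
\end{enumerate}
\end{lma}
\begin{proof}
If $M$ is compact, take $N=M$. Otherwise fix a smooth function $\zeta$ with $\zeta=1$ on $(-\infty,0]$, $\zeta'<0$ on $(0,1)$ and $\zeta=0$ on $[1,\infty)$. We take it equal to $1-e^{-1/x}$ just to the right of $0$, and to $e^{-1/(1-x)}$ just to the left of $1$. Then
\begin{equation}\label{eq:zeta}
1-\zeta+|\zeta'|+|\zeta''|\leq C|\zeta'|^{4/5}\ \text{ if }\zeta\geq\tfrac12,\qquad\zeta\leq C|\zeta'|\ \text{ if }\zeta\leq\tfrac12 .
\end{equation}
Let $L=L(n,\a)$ be large. The constants $C$ in this proof do not depend on $L$. Let $\rho$ be the heat extension of $\min\{d_0(x_0,\cdot),R+L+3\}$, which differs from its initial value by at most $1$. Put
\[
\xi(y,t)=\tau^{-1/2}\big(\rho(y,\tau)-R-L-1+L\tau^{1/4}\big).
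\]
Then $\xi\leq0$ on $B_0(x_0,R)$, and $\xi\geq1$ outside $B':=B_0(x_0,R+L+3)$. Where $0\leq\xi\leq1$, Lemma \ref{lma:heat} gives
\[
|\nabla\xi|^2+|\nabla^2\xi|\leq C\tau^{-1},\qquad\dot\xi\geq\Lambda^{-1}\big(\tfrac L4\tau^{-5/4}-C\tau^{-1}\big)\geq\tfrac L{16}\tau^{-5/4}.
\]
Let $\e(t)=\e_0(s/\tau)^L$ with $0<\e_0\leq\frac12$, and put $w=(1-\e)\zeta(\xi)+\e\in(0,1]$. Then
\begin{equation}\label{eq:wdot}
-\dot w\geq\tfrac L{32}\tau^{-5/4}|\zeta'|+\tfrac L{2\tau}\,\e(1-\zeta).
\end{equation}
The sectional curvatures of $w^{-2}g^\sharp$ are $w^2K_{ab}+w(\nabla^2_{aa}w+\nabla^2_{bb}w)-|\nabla w|^2$, in terms of $g^\sharp$. Hence
\[
\cA(w^{-2}g^\sharp)\geq2n-\frac{\dot w}w-\frac C\tau\big(1-\zeta+|\zeta'|+|\zeta''|\big).
\]
Where $\zeta\geq\frac12$, the last term is at most
\[
C(\tau^{-5/4}|\zeta'|)^{4/5}\leq C\tau^{-5/4}|\zeta'|+1
\]
in absolute value, by \eqref{eq:zeta}. Where $\zeta\leq\frac12$ it is at most $C/\tau$, while \eqref{eq:zeta} and \eqref{eq:wdot} give $-\dot w/w\geq L/(C\tau)$. In both cases $\cA(w^{-2}g^\sharp)\geq n$ once $L$ is large.

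Choose a smooth function $\varrho$ with $0$ as a regular value, such that $D=\{\varrho\geq0\}$ is compact and $\varrho\geq1$ on $B'$. Let
\[
N=\{(y,z)\in M\times\R:z^2=\varrho(y)\},\qquad P(y,z)=y,
\]
and identify $B_0(x_0,R)$ with its preimage in $\{z>0\}$. Let $\chi\geq0$ be supported in $(-\frac12,\frac12)$ with $\chi(0)>0$. Then
\[
\hat g=(w\circ P)^{-2}\big(P^*g^\sharp+\chi(z)\,dz^2\big)
\]
is a metric on $N$. Where $|z|\geq\frac12$ it is locally isometric to $w^{-2}g^\sharp$. Where $|z|\leq\frac12$ we have $w=\e(t)$. There $|\Rm(\hat g)|\leq1$ if $\e_0$ is small enough, and so $\cA(\hat g)\geq\frac L{2\tau}-\frac C\tau\geq n$.
\end{proof}

\subsection{The approximating maps}
Take $R_i\to\infty$, with sets $D_i$ from Lemma \ref{lma:close}, and take $\sigma_i\to0$. Choose $s_i\leq\sigma_i$ and $f_i$ by Lemma \ref{lma:smooth}. These determine $\Lambda_i$, $\tau_i$, $g_i^\sharp$, $\tilde g_i^\sharp$, and then $N_i$, $P_i$, $\hat g_i$. Lemma \ref{lma:exist} applies to $f_i\circ P_i$. It gives maps
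\[
F_i(\cdot,t):(N_i,\hat g_i(t))\to(\tilde M,\tilde g_i^\sharp(t)),\qquad0\leq t<T/2,
\]
whose graphs $\Gamma_i(t)$ move by mean curvature and have $\Theta>0$. For a bounded set $B\subset M$ and large $i$, we write $\Gamma_i(t)|B$ for the part of the graph over $B\subset N_i$.

When we use heat extensions on $\Gamma_i(t)$, we evaluate them at time $\tau_i(t)$ on $M$ and at time $\sigma_i+t$ on $\tilde M$. They then solve the heat equations of $g^\sharp_i$ and $\tilde g_i^\sharp$. Since $\tau_i\geq t/2$, the Hessians of $u_p$ and $\tilde u_p$ are still bounded by $Ct^{-1/2}$.

\begin{prop}\label{prop:maps}
The maps $F_i$ have the following properties.
\begin{enumerate}
\item[(a)] $\tilde d_0(F_i(p,t),\Phi(p))\leq C\sqrt{t+\sigma_i}$ for $p\in B_0(x_0,R_i-1)$.
\item[(b)] There is $\delta_0(n,\a)>0$ such that for every compact $\Omega\subset M$, every $r\leq1$ and all large $i$,
\[
\int_{\Gamma_i(t)|B_0(p,5r)}\tilde\psi\,\tilde J\,dA=\int_{\tilde M}\tilde\psi\,\dvol_{\tilde g_i^\sharp(t)}
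\]
whenever $p\in\Omega$, $t\leq\delta_0r^2$ and $\tilde\psi\in C_c(\tilde B_0(\Phi(p),4r))$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Let $\vartheta$ be smooth and non-decreasing, with $\vartheta(x)=x$ for $x\leq\frac12$ and $\vartheta$ constant on $[\frac34,\infty)$. As $T$ is small, $\vartheta(u_p)$ is constant outside a compact subset of $B_0(p,1)$. We extend it by this constant to $N_i$. The function $v=\vartheta(\tilde u_p)-\vartheta(u_p)$ on $\Gamma_i$ satisfies $v\leq C\sqrt{\sigma_i}$ at $t=0$, and $\Box_\Gamma v\leq Ct^{-1/2}$ by \eqref{eq:box}. So $v\leq C\sqrt{t+\sigma_i}$. Evaluating over the point $p$ gives $\vartheta(\tilde u_p(F_i(p,t)))\leq C\sqrt{t+\sigma_i}<\frac12$, and (a) follows.

(b) We have $F_i(\cdot,0)\to\Phi$ locally uniformly. Join these two maps by short $\tilde g(T)$-geodesics, and then follow the flow. By (a), if $\delta_0$ is small and $i$ is large, this is a homotopy from $\Phi$ to $F_i(\cdot,t)$ on $\overline{B_0(p,5r)}$ which stays within distance $r/2$ of $\Phi$. Hence $F_i(\cdot,t)|_{B_0(p,5r)}$ has degree one over $\tilde B_0(\Phi(p),4r)$.
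\end{proof}

We also carry out the same construction for $\Phi^{-1}$, and call the result the reversed maps.

\section{An integral estimate for the distortion}\label{sec:int}

This section contains the main estimate.

\begin{prop}\label{prop:int}
There is $\delta(n,\a)\in(0,\delta_0]$ such that for all $p\in M$, $r\leq\frac1{100}$ and $0<t\leq\delta r^2$,
\[
\limsup_{i\to\infty}\int_{\Gamma_i(t)|B_0(p,r)}\df\,dA\leq Ct\,r^n .
\]
\end{prop}
\begin{proof}
Fix $r$ and let $t\leq\delta r^2$. The constants $C$ below do not depend on $\delta$. We take $\delta$ so small that, for large $i$, the functions $u_p$ and $\tilde u_p$ differ from their initial values by at most $r/10$, and $\tilde d_0(F_i,\Phi)\leq r/10$. For the metrics $g_i^\sharp$ and $\tilde g_i^\sharp$, the curvature bounds give
\begin{equation}\label{eq:gdot}
-Ct^{-1}\leq\dot g_{aa},\ \dot{\tilde g}_{aa}\leq C,\qquad\text{and so}\qquad\omega\leq C.
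\end{equation}

Fix a cutoff function $\chi$ with $\chi=1$ on $(-\infty,2]$, $\chi=0$ on $[3,\infty)$ and $|\chi'|^2\leq C\chi$. Put
\[
\phi_p=\chi(u_p/r),\qquad\tilde\phi_p=\chi(\tilde u_p/r),\qquad w_p=(u_p-\tilde u_p)/r .
\]
Then $\phi_p=1$ on $B_0(p,r)$, and $|\phi_p-\tilde\phi_p|\leq C|w_p|$. The restrictions of $\phi_p$ and $\tilde\phi_p$ to $\Gamma_i(t)|B_0(p,5r)$ have compact support. Integrals which involve these functions are taken over this set. By Lemma \ref{lma:heat},
\begin{equation}\label{eq:phi}
|\partial_t\phi_p|+|\nabla^2\phi_p|+\phi_p^{-1}|\nabla\phi_p|^2\leq\frac C{r\sqrt t},
\end{equation}
and the same holds for $\tilde\phi_p$.

\begin{claim}\label{cl:area}
For large $i$, the area of $\Gamma_i(t)|B_0(p,5r)$ is at most $Cr^n$.
\end{claim}
\begin{proof}
By \eqref{eq:box} there is $C_0$ with $\Box_\Gamma(u_p+C_0\sqrt t)\geq0$. So $\psi=(10r-u_p-C_0\sqrt t)_+^3$ satisfies $\Box_\Gamma\psi\leq0$. It is supported in $B_0(p,11r)$, and it is at least $r^3$ on $B_0(p,5r)$ if $\delta$ is small. By \eqref{eq:area} and \eqref{eq:gdot}, $\frac d{dt}\int\psi\,dA\leq C\int\psi\,dA$. At $t=0$ the map is $1$-Lipschitz, so that $dA\leq\dvol_{g_i^\sharp(0)}$. The claim follows.
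\end{proof}

For a quantity $b\geq0$ defined on the graphs, let $[b](t)$ be the maximum of
\[
\sup_{0<t'\leq t}\ \sup_{q\in M}\ \limsup_{i\to\infty}\ r^{-n}\int_{\Gamma_i(t')|B_0(q,r)}b\,dA
\]
and the corresponding expression for the reversed maps. We set
\[
\cE=[\df],\qquad\cD=[\mu],\qquad\cW=\sup_p\,[\,|w_p|\,].
\]
These functions are non-decreasing. By Claim \ref{cl:area} they are bounded, and by Proposition \ref{prop:maps}(a) we have $\cW(t)\leq C\sqrt t/r$. By covering, they also control the integrals over balls of radius $5r$. Claim \ref{cl:area} and Fatou's lemma allow us to move $\limsup_i$ inside the time integrals below. By symmetry, we only need to estimate the integrals over $\Gamma_i$.

\begin{claim}\label{cl:W}
$\cW(t)\leq Cr^{-1}\sqrt t\,\cE(t)$.
\end{claim}
\begin{proof}
By \eqref{eq:box}, $|\Box_\Gamma w_p|\leq C|S|/(r\sqrt t)$. The same upper bound holds for $\Box_\Gamma v$, where $v=\sqrt{w_p^2+\e}$. For $\phi=\phi_q$ we have
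\[
\frac d{dt}\int\phi v\,dA=\int\Big[\phi\,\Box_\Gamma v+v\big(\partial_t\phi+\tr_\Gamma\nabla^2\phi+2\,d\phi(H)-\phi|H|^2+\phi\omega\big)\Big]dA .
\]
Now $2\,d\phi(H)-\phi|H|^2\leq C\phi^{-1}|\nabla\phi|^2$. So by \eqref{eq:gdot} and \eqref{eq:phi},
\[
\frac d{dt}\int\phi v\,dA\leq\frac C{r\sqrt t}\int_{\Gamma_i(t)|B_0(q,5r)}(\df+v)\,dA .
\]
We integrate in time, and let $\e\to0$ and then $i\to\infty$. At $t=0$ we have $|w_p|\leq C\sqrt{\sigma_i}/r\to0$. This gives $\cW\leq Cr^{-1}\sqrt t\,(\cE+\cW)$. For small $\delta$ the last term can be absorbed.
\end{proof}

Now fix $p$ and drop it from the notation. For the original flows, consider
\[
V(t)=\int_M\chi\big(u(\cdot,t)/r\big)\,\dvol_{g(t)},\qquad\tilde V(t)=\int_{\tilde M}\chi\big(\tilde u(\cdot,t)/r\big)\,\dvol_{\tilde g(t)} .
\]
The derivatives of both functions lie between $-Cr^nt^{-1}$ and $Cr^{n-1}t^{-1/2}$. In particular the limits $V(0)$ and $\tilde V(0)$ exist. By Proposition \ref{prop:maps}(b),
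\[
V_i(t):=\int\phi J\,dA=\Lambda_i^{n/2}V(\tau_i),\qquad\tilde V_i(t):=\int\tilde\phi\tilde J\,dA=\tilde V(\sigma_i+t).
\]
Since $\lim_i\Lambda_i=1+O(t)$ and $\lim_i\tau_i=t+O(t^2)$, we have
\begin{equation}\label{eq:V}
\big|\lim_iV_i(t)-V(t)\big|\leq Ctr^n,\qquad\lim_i\tilde V_i(t)=\tilde V(t),
\end{equation}
for $0\leq t\leq\delta r^2$.

\begin{claim}\label{cl:D}
$\cD(t)\leq C(\cW(t)+t)$, and $V(0)=\tilde V(0)$.
\end{claim}
\begin{proof}
We have $V_i-\tilde V_i=\int\phi\mu\,dA+\int(\phi-\tilde\phi)\tilde J\,dA$. By \eqref{eq:V},
\[
0\leq\limsup_i\int\phi\mu\,dA\leq V(t)-\tilde V(t)+C(\cW(t)+t)r^n .
\]
The same inequality for the reversed maps gives $V-\tilde V\leq C(\cW+t)r^n$. Inserting this above yields the bound for $\cD$. We also see that $|V-\tilde V|\leq C(\cW+t)r^n$, which tends to $0$ with $t$.
\end{proof}

The quantity $\mu$ does not control $|S|$ where the graph is nearly vertical. To deal with these parts we use the excess area
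\[
X_i(t)=\int\big[\phi(1-J)+\tilde\phi(1-\tilde J)\big]dA=\int(\phi+\tilde\phi)\,dA-V_i-\tilde V_i .
\]

\begin{claim}\label{cl:X}
$\displaystyle\limsup_ir^{-n}X_i(t)\leq C\int_0^t\Big(\frac{\cE(t')}{r\sqrt{t'}}+\frac{\cD(t')+\cW(t')}{t'}\Big)dt'$.
\end{claim}
\begin{proof}
We differentiate $V_i$ and $\tilde V_i$ as integrals over $M$ and $\tilde M$, and then write the results as integrals over $\Gamma_i$, using Proposition \ref{prop:maps}(b). This gives
\[
V_i'=\int\big(\Box\phi+\tfrac12\phi\tr\dot g\big)J\,dA,\qquad
\tilde V_i'=\int\big(\tilde\Box\tilde\phi+\tfrac12\tilde\phi\tr\dot{\tilde g}\big)\tilde J\,dA ,
\]
where all operators refer to $g_i^\sharp$ and $\tilde g_i^\sharp$. Let $\bar\phi=\frac12(\phi+\tilde\phi)$. By \eqref{eq:box} and \eqref{eq:area}, we have $X_i'\leq\int(\mathbf I+\mathbf{II})\,dA$, where
\begin{align*}
\mathbf I&=(1-J)\Box\phi+(1-\tilde J)\tilde\Box\tilde\phi+\sum_aS_a\big(\tilde\nabla^2_{aa}\tilde\phi-\nabla^2_{aa}\phi\big),\\
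\mathbf{II}&=\frac12\sum_a\dot g_{aa}\big[\bar\phi(1+S_a)-\phi J\big]+\frac12\sum_a\dot{\tilde g}_{aa}\big[\bar\phi(1-S_a)-\tilde\phi\tilde J\big].
\end{align*}
By Lemma \ref{lma:alg}(a) and \eqref{eq:phi}, $\mathbf I\leq C\df/(r\sqrt t)$. By Lemma \ref{lma:alg}(a) and (b), each square bracket in $\mathbf{II}$ lies between $-C(\mu+|w|)$ and $C(\df+|w|)$. In \eqref{eq:gdot} only the lower bound is singular. Hence
\begin{equation}\label{eq:Xprime}
X_i'(t)\leq C\int_{\Gamma_i(t)|B_0(p,5r)}\Big(\frac{\df}{r\sqrt t}+\frac{\mu+|w|}t\Big)dA .
\end{equation}

Next we estimate $X_i$ at a small time $t_*$. By \eqref{eq:phi} and Claim \ref{cl:area}, $\frac d{dt}\int\phi\,dA\leq Cr^{n-1}t^{-1/2}$. At $t=0$ we have $\int\phi\,dA\leq V_i(0)$. Using \eqref{eq:V} and $\cW(t_*)\leq C\sqrt{t_*}/r$, we find
\[
\limsup_iX_i(t_*)\leq2V(0)-V(t_*)-\tilde V(t_*)+Cr^{n-1}\sqrt{t_*}.
\]
By Claim \ref{cl:D}, the right hand side tends to $0$ with $t_*$. The claim follows if we integrate \eqref{eq:Xprime} over $[t_*,t]$, and let $i\to\infty$ and then $t_*\to0$.
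\end{proof}

By Lemma \ref{lma:alg}(c),
\[
\int\phi\,\df\,dA\leq X_i+C\int_{\Gamma_i(t)|B_0(p,5r)}(\mu+|w|)\,dA .
\]
By Claims \ref{cl:W} and \ref{cl:D}, for $t'\leq t$ we have
\[
\cD(t')+\cW(t')\leq Cr^{-1}\sqrt{t'}\,\cE(t)+Ct'.
\]
Together with Claim \ref{cl:X}, these give
\[
\cE(t)\leq Cr^{-1}\sqrt t\,\cE(t)+Ct\leq C\sqrt\delta\,\cE(t)+Ct .
\]
Since $\cE$ is finite, we conclude that $\cE(t)\leq Ct$ if $\delta$ is small.
\end{proof}

\section{Almost isometries at small times}\label{sec:pt}

In this section only, the constants may depend on a compact set through \eqref{eq:inj}.

\begin{prop}\label{prop:pt}
Let $\Omega\subset M$ be compact and let $t_k\to0$. For large $k$ there are smooth maps $\varphi_k$ from a neighbourhood of $\Omega$ to $\tilde M$, such that on $\Omega$ we have $\varphi_k\to\Phi$ uniformly and
\[
t_k^{m/2}\big|\nabla^m\big(\varphi_k^*\tilde g(t_k)-g(t_k)\big)\big|_{g(t_k)}\leq C_\Omega\,t_k^{1/(4n)}\qquad\text{for }0\leq m\leq10 .
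\]
\end{prop}
\begin{proof}
Let $\Omega'$ be the closed $1$-neighbourhood of $\Omega$ for $d_0$. Put
\[
r_k=\sqrt{t_k/\delta},\qquad\ell_k=t_k^{\frac12+\frac1{100n}},\qquad t_k'=t_k-\ell_k^2 .
\]
By Proposition \ref{prop:int} and a finite covering, we can choose $i=i(k)$ so large that
\begin{equation}\label{eq:L1}
\int_{\Gamma_i(t)|B_0(p,5r_k)}\df\,dA\leq Ct_k^{1+n/2}=Ct_k^{0.99}\ell_k^n
\end{equation}
for all $p\in\Omega'$ and $t\in\{t_k',t_k\}$. We also arrange that $\sigma_i\leq t_k^2$, and that Proposition \ref{prop:maps} applies on $\Omega'$ with $r=r_k$. Let $\varphi_k=F_i(\cdot,t_k)$. Then $\varphi_k\to\Phi$ uniformly on $\Omega'$.

Take any points $p_k\in\Omega'$, and use normal coordinates $x$ and $y$ at time $t_k$ centred at $p_k$ and $\varphi_k(p_k)$. We rescale parabolically by $\ell_k^{-1}$, so that $[t_k',t_k]$ becomes $[0,1]$. Since $\ell_k/\sqrt{t_k}\to0$, it follows from \eqref{eq:inj} and Shi's estimates that the ambient metrics converge smoothly to $\frac12(|dx|^2+|dy|^2)$.

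By Lemma \ref{lma:alg}(a), we have $1\leq J+C\df$ and $1\leq\tilde J+C\df$. By \eqref{eq:L1}, the first inequality shows that the area measures at time $0$ subconverge to a measure $\mathfrak m$ whose projection to the $x$-plane is at most Lebesgue measure. The second inequality, integrated against a non-negative function of $y$ over $\Gamma_i(t'_k)|B_0(p_k,5r_k)$, shows the same for the $y$-plane by Proposition \ref{prop:maps}(b). Now
\[
e^{-(|x-x_0|^2+|y-y_0|^2)/8\tau}\leq\tfrac12e^{-|x-x_0|^2/4\tau}+\tfrac12e^{-|y-y_0|^2/4\tau}.
\]
Hence $\int\rho_{z_0,\tau}\,d\mathfrak m\leq1$ for all $z_0=(x_0,y_0)$ and $\tau$, and Lemma \ref{lma:white} applies.

The points $p_k$ were arbitrary, and the argument applies to any subsequence. So over $\Omega'$, the second fundamental form of $\Gamma_i(t_k)$ and its derivatives are uniformly bounded at scale $\ell_k$. In particular $\ell_k^m|\nabla^m_\eta S|\leq C_m$ for all $m$. If $|S|=\theta$ at a point over the $\frac12$-neighbourhood of $\Omega$, then $|S|\geq\theta/2$ on an intrinsic ball of radius $\theta\ell_k/C$, whose area is at least $(\theta\ell_k)^n/C$. Thus \eqref{eq:L1} gives $\theta^{n+1}\leq Ct_k^{0.99}$. Interpolating between $C^0$ and $C^{2m}$, we obtain
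\[
t_k^{m/2}|\nabla_\eta^mS|\leq Ct_k^{\frac{0.99}{2n+2}-\frac m{100n}}\leq Ct_k^{1/(4n)}\qquad\text{over }\Omega,\text{ for }m\leq10 .
\]

Recall that $g_i^\sharp(t_k)=\eta+S$ and $\varphi_k^*\tilde g_i^\sharp(t_k)=\eta-S$. At time $t_k$ we have
\[
|\Lambda_i-1|+|\tau_i/t_k-1|+\sigma_i/t_k\leq Ct_k.
\]
So by Shi's estimates, $g_i^\sharp(t_k)$ and $\tilde g_i^\sharp(t_k)$ differ from $g(t_k)$ and $\tilde g(t_k)$ by $O(t_k)$ in $C^{10}$ at scale $\sqrt{t_k}$. The proposition follows.
\end{proof}

\section{Stability without non-collapsing}\label{sec:stab}

\subsection{A global estimate}
The stability theorems of \cite{CLaiL25,CLavL26} assume an injectivity radius bound, which we do not have. Because of the polynomial rate in Proposition \ref{prop:pt}, a weaker estimate is enough for us, and it follows from the maximum principle. We use that the Lichnerowicz heat equation almost preserves two-non-negativity. For weakly PIC1 flows this is due to Chan--Lee--Peachey \cite{CLP24}, and it was noted in \cite{DHP26} that their argument only uses $\Ric_2\geq0$.

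\begin{prop}\label{prop:stab}
There is $\e_1(n,\a)>0$ such that the following holds. Let $0<s<T$, and let $h_s$ be a smooth compactly supported symmetric $2$-tensor with
\[
s^{m/2}|\nabla^mh_s|_{g(s)}\leq\e\quad\text{for }m\leq10,\qquad\e\big(1+\log(T/s)\big)\leq\e_1 .
\]
Then there are a complete Ricci flow $g'(t)$, $t\in[s,T]$, with $g'(s)=g(s)+h_s$, and diffeomorphisms $\Psi_t$ of $M$, such that
\begin{enumerate}
\item[(a)] $|(\Psi_t)_*g'(t)-g(t)|_{g(t)}\leq C\e$ and $d_t(\Psi_t(x),x)\leq C\e$;
\item[(b)] $|\nabla^m\Rm(g'(t))|\leq Ct^{-1-m/2}$ for $m\leq4$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $g(t)+h(t)$ be the Ricci--DeTurck flow with background $g(t)$ and $h(s)=h_s$. It satisfies
\[
(\partial_t-\Delta_L)h=Q,\qquad|Q|\leq C\big(|h||\nabla^2h|+|\nabla h|^2+|\Rm||h|^2\big),
\]
where $\Delta_L$ is the Lichnerowicz Laplacian of $g(t)$. We use the standard small data theory of this system; see \cite{Shi89,Sim02} and \cite[Appendix A]{BK22}. There is $\theta_0(n,\a)>0$ such that, if $\e\leq\theta\leq\theta_0$, then the solution can be continued as long as $|h|\leq\theta$, and up to that time
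\begin{equation}\label{eq:hder}
t^{m/2}|\nabla^mh|\leq C\theta\qquad\text{for }m\leq6 .
\end{equation}
These estimates are local at scale $\sqrt t$. They do not involve the injectivity radius, since one can pull back by the exponential map. In particular $|Q|\leq C\theta^2/t$.

The tensor $Y=g+2t\Ric$ satisfies $(\partial_t-\Delta_L)Y=0$. As $T$ is small, $\frac12g\leq Y\leq Cg$. Consider $U=\nu(t)Y\pm h$, where
\[
\nu(s)=2\e,\qquad\nu'=C_1(\nu+\theta+\theta^2/t).
\]
Let $\lambda$ be the sum of the two lowest eigenvalues of $U$. Then $\lambda\geq0$ at time $s$. At a given point, choose an orthonormal eigenframe with $\lambda=U_{11}+U_{22}$, and extend it as in the proof of Lemma \ref{lma:exist}. At that point,
\[
\Box(U_{11}+U_{22})\geq2K_{12}\lambda+2\sum_{b\geq3}(K_{1b}+K_{2b})U_{bb}+\nu'-2|Q| .
\]
Since $K_{1b}+K_{2b}+2\geq0$ and $U_{bb}\geq\lambda/2$, we have
\[
(K_{1b}+K_{2b})U_{bb}\geq\tfrac12(K_{1b}+K_{2b}+2)\lambda-2|U| .
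\]
Also $|U|\leq C\nu+\theta$. So if $C_1(n,\a)$ is large, then $\Box\lambda\geq-Cs^{-1}|\lambda|$ in the barrier sense. Both $\lambda$ and the curvature are bounded, so the maximum principle gives $\lambda\geq0$.

It follows that $|h_{aa}+h_{bb}|\leq C\nu$ for $a\neq b$ in every orthonormal frame. Because $n\geq3$, this implies
\[
|h|\leq C\nu\leq C_2\big(\e+T\theta+\theta^2\log(T/s)\big),
\]
with $C_2(n,\a)\geq1$. We may assume that $C_2T\leq\frac18$. Take $\theta=8C_2\e$. If $\e_1$ is small, then $\theta\leq\theta_0$ and $|h|\leq\theta/2$. Hence the solution exists on $[s,T]$ and satisfies \eqref{eq:hder}.

The DeTurck vector field is bounded by $C|\nabla h|\leq C\e t^{-1/2}$. So it generates diffeomorphisms $\Psi_t$ with $\Psi_s=\mathrm{id}$, for which $g'=\Psi_t^*(g+h)$ is a Ricci flow. Since $g(t)\leq2g(t')$ for $t'\leq t$, integration gives $d_t(\Psi_t(x),x)\leq C\e$. The other assertions follow from \eqref{eq:hder}.
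\end{proof}

\subsection{Localization}
The next lemma is a quantitative relative of the uniqueness theorem in \cite{Lee25}. Its proof uses a PDE--ODE system as in Kotschwar \cite{Kot14}, and it needs no gauge.

\begin{lma}\label{lma:local}
For $n\in\mathbb N$ and $B>0$ there is $L$ with the following property. Let $0<s<T\leq1$ and $R\geq L$. Let $g_1(t)$, $t\in[s,T]$, be a complete Ricci flow. Let $g_2(t)$ be a Ricci flow on $B_{g_1(s)}(x,R+2)$ with $g_2(s)=g_1(s)$. If both flows satisfy $|\nabla^m\Rm|\leq Bt^{-1-m/2}$ for $m\leq4$, then
\[
|g_2-g_1|_{g_1}(x,t)\leq e^{L-R}\qquad\text{for all }t\in[s,T].
\]
\end{lma}
\begin{proof}
Norms and derivatives refer to $g_1(t)$. In this proof $C$ and $\b$ depend only on $n$ and $B$, and not on $L\geq\b+2$. Put $h=g_2-g_1$ and
\[
Z=\sum_{m=0}^2t^{m/2}|\nabla^mh|,\qquad\rho=d_{g_1(t)}(x,\cdot)+L\sqrt t,\qquad w=\exp\Big(\frac{\rho-R}{\sqrt t}\Big).
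\]
By Lemma \ref{lma:dist}, $\rho-(L-\b)\sqrt t$ is non-decreasing in $t$. So if $(y,t)$ lies in the compact set $\mathcal U=\{\rho\leq R\}$, then so does $(y,t')$ for all $s\leq t'\leq t$. Moreover,
\begin{equation}\label{eq:wt}
\partial_tw\geq\frac{L-\b}{2t}\,w\qquad\text{on }\mathcal U,\text{ for almost every }t.
\end{equation}
It suffices to show that $Z\leq w/2$ on $\mathcal U$. Since $Z=0$ at time $s$, we may argue by continuity. We assume the inequality up to some time, and improve it to $Z\leq w/4$ up to that time.

Let $(y,t)\in\mathcal U$, and let $\mathcal P=B_{g_1(t)}(y,\sqrt t)\times[\max\{s,t/2\},t]$. For $(y',t')\in\mathcal P$ we have
\[
\rho(y',s)\leq\rho(y',t')\leq\rho(y',t)\leq\rho(y,t)+\sqrt t\leq R+\sqrt t .
\]
In particular $g_2$ is defined on $\mathcal P$. We claim that on $\mathcal P$ the two metrics are uniformly equivalent and
\begin{equation}\label{eq:ZP}
Z\leq Cw(y,t).
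\end{equation}
If $(y',t')\in\mathcal U$, then $w(y',t')\leq\min\{1,e\,w(y,t)\}$, and the claim follows from our assumption. Otherwise $w(y,t)\geq e^{-1}$. In that case let $t''=\max\{s,t/4\}$. Either $t''=s$, or $(y',t'')\in\mathcal U$ because $L-\b\geq2$. So $Z(y',t'')\leq\frac12$. We integrate the evolution equations of the two metrics, of the difference of their connections, and of its derivative over $[t'',t']$. The curvature bounds then show that the metrics are uniformly equivalent and that $Z(y',t')\leq C$. This proves the claim.

Now rescale so that $t=1$, and let $D_m=\nabla_{g_2}^m\Rm(g_2)-\nabla^m\Rm(g_1)$. On $\mathcal P$ we have $|D_0|\leq CZ$. For $m=0,1$, subtracting the evolution equations of the curvatures gives
\[
|\Box D_m|\leq C\big(Z+|D_0|+|D_m|\big),\qquad|D_{m+1}-\nabla D_m|\leq CZ .
\]
The interior gradient estimate for the heat equation bounds $|\nabla D_m|$ by $C\sup(|D_m|+|\Box D_m|)$ on a smaller cylinder. It holds down to time $s$, where $D_m=0$, and as before it does not involve the injectivity radius. Applying it twice and using \eqref{eq:ZP}, we obtain
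\[
|D_0|+|D_1|+|D_2|\leq Cw\qquad\text{at }(y,t).
\]
Since $\partial_th=-2(\Ric(g_2)-\Ric(g_1))$, we have $\partial_tZ\leq C(Z+|D_0|+|D_1|+|D_2|)$. Scaling back, we get $\partial_tZ\leq Cw/t$ on $\mathcal U$. By \eqref{eq:wt}, this integrates to $Z\leq\frac{2C}{L-\b}w$, which is at most $w/4$ if $L$ is large.
\end{proof}

\section{Uniqueness under a lower curvature bound}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $t\in(0,T]$ and a large $R$. Let $t_k\to0$, and let $\varphi_k$ be given by Proposition \ref{prop:pt} with $\Omega=\overline{B_0(x_0,5R)}$. Choose cutoff functions $\chi_k$ which are supported in $\Omega$, equal to $1$ on $B_0(x_0,4R)$, and satisfy $|\nabla^m\chi_k|_{g(t_k)}\leq C_mt_k^{-m/2}$. They can be obtained from the heat extension of $\min\{d_0(x_0,\cdot),6R\}$. The tensors
\[
h_k=\chi_k\big(\varphi_k^*\tilde g(t_k)-g(t_k)\big)
\]
satisfy the derivative bounds of Proposition \ref{prop:stab} with $s=t_k$ and $\e=\e_k=C_\Omega t_k^{1/(4n)}$. Since $\e_k\log(1/t_k)\to0$, that proposition applies for large $k$. It gives Ricci flows $g_k'$ and diffeomorphisms $\Psi_{k,t}$.

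On $B_0(x_0,4R)$ the map $\varphi_k$ is an immersion. So $\varphi_k^*\tilde g$ is a Ricci flow there, and it agrees with $g_k'$ at time $t_k$. Both flows satisfy the curvature bounds of Lemma \ref{lma:local} with $B=B(n,\a)$. Hence
\[
\varphi_k^*\tilde g(t)\leq(1+Ce^{-R})\,g_k'(t)\qquad\text{on }B_0(x_0,R),
\]
where $C$ does not depend on $R$. By Proposition \ref{prop:stab}(a), the maps $\Phi_k=\varphi_k\circ\Psi_{k,t}^{-1}$ are defined on $B_0(x_0,R/2)$ and converge uniformly to $\Phi$ there. They satisfy
\[
\Phi_k^*\tilde g(t)\leq(1+Ce^{-R})(1+C\e_k)\,g(t).
\]

Given $x,y\in M$, take $R$ so large that a minimizing $g(t)$-geodesic from $x$ to $y$ lies in $B_0(x_0,R/2)$. Letting $k\to\infty$ and then $R\to\infty$, we obtain
\[
d_{\tilde g(t)}(\Phi(x),\Phi(y))\leq d_{g(t)}(x,y).
\]
The same argument applies to $\Phi^{-1}$, so equality holds. By the Myers--Steenrod theorem, $\Phi$ is a diffeomorphism and $\Phi^*\tilde g(t)=g(t)$.
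\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pic1}]
We use the curvature decay lemma \cite[Lemma 3.4]{Lai19}; see \cite{ST22} for $n=3$. It gives $\a$ and $\hat T$, depending only on $n,\kappa,v_0$, with the following property. If a complete Ricci flow satisfies $\Rm+\kappa\,\mathrm{Id}\in\mathrm C_{\mathrm{PIC1}}$ and $\Vol_{g(t_0)}B_{g(t_0)}(x,1)\geq v_0$, then
\[
|\Rm|(x,t)\leq\frac\a{t-t_0}\qquad\text{for }0<t-t_0\leq\hat T.
\]
In case (b) we let $t_0\to0$, and Theorem \ref{thm:main} applies on $(0,\min\{T,\hat T\}]$.

In case (a), the lower bound on the scalar curvature shows that the total volume stays bounded from below as $t\to0$. By the diameter bound and volume comparison, the assumption of (b) holds. By compactness, the bound $|\Rm|\leq\a/t$ then extends to $(0,T]$ with a larger $\a$, and Theorem \ref{thm:main} applies on $(0,T]$.
\end{proof}

\end{document}
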